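\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\m}{\mathfrak m}
\newcommand{\spl}{\mathsf s}
\newcommand{\en}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Sharp Weyl law without non-collapsing]{A Sharp Weyl Law without Non-collapsing via the Laplace Comparison Remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}
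\maketitle

\noindent\textbf{Abstract.} \textit{For a closed manifold $(M^{n\ge2},g)$ of diameter $D$ with non-negative Ricci curvature, we show that the counting function of $\sqrt{-\Delta}$ satisfies
$|N(\lambda)-\frac{\omega_n}{(2\pi)^n}\Vol(M)\lambda^n|\le C_n(1+D\lambda)^{n-1}$, where $C_n$ depends on the dimension alone. An analogous bound holds under any lower Ricci bound, however small the volume is. The geometric input is a codimension one packing estimate for collapsed balls.}

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ and diameter $D$ with
\[
\Ric\ge-(n-1).
\]
Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $\sqrt{-\Delta}$, and let $N(\lambda)$ count those in $[0,\lambda]$. Levitan \cite{Lev}, Avakumovi\'c \cite{Ava} and H\"ormander \cite{Hor} proved
\begin{equation}\label{eq:weyl}
N(\lambda)=c_n\Vol(M)\lambda^n+O(\lambda^{n-1}),\qquad c_n:=\frac{\omega_n}{(2\pi)^n}.
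\end{equation}
The implied constant depends on derivatives of the metric. Even the low regularity version of Bronstein and Ivrii \cite{BI} needs a modulus of continuity for the first derivatives.

How much of \eqref{eq:weyl} follows from the lower Ricci bound? Gromov \cite[Appendix C]{Gro} proved $N(\lambda)\le C(n,D)(1+\lambda)^n$ and asked for an asymptotically sharp bound in terms of the volume; see \cite[\S1.2]{HKP}. Buser's answer \cite{Bus}, in the form given in \cite{HKP}, is $N(\lambda)\le C_n\Vol(M)(1+\lambda^n+\operatorname{inj}^{-n})$. It involves the injectivity radius and loses Weyl's constant. Chitour, Prandi and Rizzi \cite{CPR} recovered the constant, with a relative error of order $1/\log\lambda$, assuming two-sided sectional curvature bounds and a lower bound on the injectivity radius. The leading term of \eqref{eq:weyl} persists on non-collapsed limit spaces \cite{AHT,ZZ}. On collapsed limits, Dai, Honda, Pan and Wei \cite{DHPW} showed that $N(\lambda)$ need not even be asymptotic to a power of $\lambda$.

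We prove that nevertheless \eqref{eq:weyl} holds uniformly, with its sharp remainder and with no assumption that prevents collapse. Let $\Cov(M)$ be the least number of unit balls that cover $M$. Volume comparison gives $\Cov(M)\le C(n,D)$.

\begin{theorem}[Uniform Weyl law]\label{main}
There is a constant $C_n$, depending only on $n$, such that every closed connected $(M^{n\ge2},g)$ with $\Ric\ge-(n-1)$ satisfies
\begin{equation}\label{eq:main}
\bigl|N(\lambda)-c_n\Vol(M)\lambda^n\bigr|\le C_n\Cov(M)(1+\lambda)^{n-1}\qquad\text{for all }\lambda\ge0.
\end{equation}
If $\Ric\ge0$, the right side can be replaced by $C_n(1+D\lambda)^{n-1}$, and
\begin{equation}\label{eq:eigen}
\left|\lambda_k-2\pi\Bigl(\frac{k}{\omega_n\Vol(M)}\Bigr)^{1/n}\right|\le C_n\frac{D^{n-1}}{\Vol(M)}\qquad\text{for all }k\ge1.
\end{equation}
\end{theorem}

The round sphere shows that the exponent $n-1$ is optimal. The dependence on the volume is optimal too. On the torus $\R^{n-1}/\mathbb Z^{n-1}\times\R/\eps\mathbb Z$, at frequency $c/\eps$ with $c$ small and fixed, the two sides of \eqref{eq:main} are comparable as $\eps\to0$, and so are those of \eqref{eq:eigen}.

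Together with Buser's upper bound $\lambda_k\le C_n(1+k/\Vol(M))^{1/n}$ (see \cite[\S1.3]{HKP}), \eqref{eq:main} bounds the multiplicity of $\lambda_k$ by $C_n\Cov(M)(1+k/\Vol(M))^{1-1/n}$. This is the growth rate asked for in \cite[Open Problem 2]{HKP}. Here the geometry enters as a factor rather than as an additive term, and the injectivity radius does not appear.

Collapse is handled by the following estimate.

\begin{theorem}[Packing of collapsed balls]\label{thm:packing}
There are $v_n>0$ and $C_n<\infty$ with the following property. Let $(M^{n\ge2},g)$ be complete with $\Ric\ge-(n-1)$. If the balls $B_{x_i}(r_i)$ are disjoint, $x_i\in B_p(1)$, $r_i\le1$ and $\Vol(B_{x_i}(r_i))\le v_nr_i^n$, then
\[
\sum_ir_i^{n-1}\le C_n .
\]
\end{theorem}

\begin{corollary}\label{cor:geom}
\textup{(1)} In a collapsed limit of complete $n$-manifolds with $\Ric\ge-(n-1)$, every unit ball is covered by $C_nr^{1-n}$ balls of radius $r$, for each $r\le1$. In particular its $\mathcal H^{n-1}$-measure is at most $C_n$.

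\textup{(2)} Every complete $n$-manifold with $\Ric\ge-(n-1)$ satisfies $\int_{B_p(1)}|\Ric|^{1/2}\le C_n$.
\end{corollary}

Part (1) strengthens the theorem of Cheeger and Colding \cite[Theorem 3.1]{CC97} that collapsed limits have Hausdorff dimension at most $n-1$. Part (2) with exponent $1$ is the local form of Yau's conjecture \cite[Conjecture 3.5]{Nab}, which is now known to be false \cite{HZ,Xu}.

Our use of the remainder measure follows the quantitative rigidity theorem of Huang, Luo and Zhou \cite{HLZ}. They retain the error in the Laplace comparison as a non-negative measure, which accounts exactly for the loss in the Bishop--Gromov inequality. They then bound the Hessian defect of a conical function in $L^2$, deduce a cone estimate with polynomial error at each scale, and add the errors until the smoothness of $M$ identifies the model. Our proof of the local Weyl law resembles these last three steps. We do not use their Green function expansion, which in general needs curvature to vanish at the pole.

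The remainder measure $w=n\,d\!\Vol-\Delta(d_p^2/2)$ drives Theorem~\ref{thm:packing}. A ball $B$ of radius $s$ across which $d_p$ cannot keep growing at almost unit speed carries $w$-mass at least of order $\Vol(B)/s$. So at almost every point of infinite volume density, in the sense of $\mathcal H^{n-1}$, every blow-up contains a line. At a point of finite density, $w$ vanishes after blowing up, and a second blow-up gives a line. We feed this into a dimension reduction in the spirit of Federer \cite{Fed}, applied to limits of packing measures.

On a non-collapsed ball we construct a map $U$ into a Euclidean space whose conical functions $F_x=\frac12|U-U(x)|^2$ have Hessian defect controlled in $L^2$. The spectral analogue of being a cone is that the eigenvalue distribution is homogeneous of degree $n$. We prove this up to a polynomial error:
\begin{equation}\label{eq:introcone}
\Bigl|\sum_j\psi(\lambda_j)\int\chi\ph_j^2\Bigr|\le C\mu^{n-1}W^{-1/4}\qquad\text{if }\int\psi(s)s^{n-1}ds=0 .
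\end{equation}
Here $\ph_j$ are the eigenfunctions, $\chi$ is a cutoff function and $\psi$ is a bump of width $W$ at frequency $\mu$. The proof combines Morawetz multipliers, used as by Perthame and Vega \cite{PV} and averaged over the center as in \cite{CKSTT}, with a bilinear variant of the sum rules of Harrell and Stubbe \cite{HS}. Adding \eqref{eq:introcone} over dyadic $W$ gives the error $(\lambda r)^{n-1}$ on a non-collapsed ball of radius $r$. These errors are summed over balls of variable size, as Seeley \cite{See} did near a boundary. Theorem~\ref{thm:packing} is exactly the bound this requires. Since compactness is used, $C_n$ is not explicit.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:pre} collects known results. Section~\ref{sec:pack} proves Theorem~\ref{thm:packing}. Section~\ref{sec:conical} constructs the conical functions and bounds the density of spectral clusters. Section~\ref{sec:cone} proves \eqref{eq:introcone} and the local Weyl law. Theorem~\ref{main} is proved in Section~\ref{sec:proof}.

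\section{Preliminaries}\label{sec:pre}

\subsection*{Notations}
Manifolds are complete and connected, of dimension $n\ge2$, with $\Ric\ge-(n-1)$. Constants $C,c$ depend only on $n$ unless we say otherwise. We fix
\[
\alpha:=n-\tfrac74>0 .
\]
Let $\mathcal V_x(r)$ be the ratio of $\Vol(B_x(r))$ to the volume of a hyperbolic ball of radius $r$. It is non-increasing in $r$. Volume comparison and the Poincar\'e inequality are used without comment.

Fix a metric that induces pointed Gromov--Hausdorff convergence of proper length spaces. For such a space $(X,d)$, let $\spl_k(x,r)$ be the distance from $(X,r^{-1}d,x)$ to the closed class of products $\R^k\times Z$. For a harmonic map $u$ into $\R^k$, put $G=(\langle\nabla u_i,\nabla u_j\rangle)_{ij}$ and
\[
\eps_u(x,s):=\fint_{B_x(s)}\bigl(|G-I|+s^2|\hess u|^2\bigr).
\]
A \emph{$\delta$-splitting map for $B_x(r)$} is a harmonic map $u:B_x(4r)\to\R^k$ with $|\nabla u|\le C_0(n)$ and $\eps_u(x,4r)\le\delta$.

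\subsection*{Known results}
\begin{enumerate}
\item[(F1)] \cite[Theorem 6.33]{CC96} For $r\le1$ there is a smooth $0\le\phi\le1$, equal to $1$ on $B_x(r)$ and supported in $B_x(2r)$, with $r|\nabla\phi|+r^2|\Delta\phi|\le C$. Bochner's formula gives $\int|\hess f|^2\le\int(\Delta f)^2+(n-1)\int|\nabla f|^2$ for $f\in C_c^\infty$.

\item[(F2)] (\cite{CC96}; see also \cite[\S4]{CJN}, \cite{ABS}.) If $r$ and $\spl_k(x,r)$ are small in terms of $n,\delta$, there is a $\delta$-splitting map into $\R^k$ for $B_x(r)$. Conversely, let $(M_j,x_j)\to(X,x)$ with $\Ric_{M_j}\ge-o(1)$. Let $u_j:B_{x_j}(R_j)\to\R^k$ be harmonic, where $R_j\to\infty$, $u_j(x_j)=0$, $|\nabla u_j|\le C_0$ and $\eps_{u_j}(x_j,s)\to0$ for every $s\ge1$. Then $X=\R^k\times Z$, and a subsequence of $u_j$ converges to the projection.

\item[(F3)] \cite{Col} For small $r$, the ball $B_x(r)$ is Gromov--Hausdorff close at scale $r$ to a ball of $\R^n$ if and only if $\mathcal V_x(r)$ is close to $1$, with moduli depending only on $n$.

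\item[(F4)] \cite{GMS,Gig15,Gig13} Pointed $\mathrm{RCD}(0,l)$ spaces $(Z,d,\m,z)$ with $\m(B_z(1))=1$ form a compact class of proper geodesic spaces. For $l=n$ it contains the measured limits of $n$-manifolds with $\Ric\ge-o(1)$. On such a space $s^{-l}\m(B_z(s))$ is non-increasing. If $Z$ is not a point, then $|\nabla d_p|=1$ a.e., and $\Delta(d_p^2/2)$ is a Radon measure bounded above by $l\m$. If $Z$ contains a line and $l$ is an integer, then $Z=\R\times Z'$ as a metric measure space, where $Z'$ is $\mathrm{RCD}(0,l-1)$, or a point if $l=1$.

\item[(F5)] If $\Vol(B_p(1))\ge v$ and $s\le1$, the $s$-neighborhood of $\{x\in B_p(3):\mathcal V_x(s)<1-\delta\}$ has volume at most $C(n,v,\delta)s^2$. This is \cite[Theorem 1.7]{CJN} with $k=n-2$, after a fixed rescaling. Indeed, non-collapsed limits have no singular stratum of codimension one \cite[Theorem 6.2]{CC97}, so small almost $(n-1)$-symmetric balls are almost Euclidean, and (F3) applies.

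\item[(F6)] \cite{LY86,JLZ} For $t\le1$ the kernel $\mathsf p_t$ of $P_t=e^{t\Delta}$ satisfies
\[
\mathsf p_t(x,y)\ge\frac{e^{-Cd(x,y)^2/t}}{C\Vol(B_x(\sqrt t))},\qquad
(\mathsf p_t+\sqrt t\,|\nabla_x\mathsf p_t|)(x,y)\le\frac{Ce^{-d(x,y)^2/(Ct)}}{\Vol(B_x(\sqrt t))}.
\]
\end{enumerate}

\subsection*{Propagation of splitting}
The next lemma is the weighted maximal function argument of \cite{BNS,BMS}, with a different weight. It needs no volume bound.

\begin{lemma}\label{lem:prop}
Let $u$ be a $\delta$-splitting map for $B_x(r)$, with $r,\delta\le1$. There are countably many \emph{exceptional balls} $B_{y_b}(s_b)$, centered in $B_x(r)$, with $\sum_bs_b^\alpha\le C\sqrt\delta\,r^\alpha$ and the following property. If $0<t\le r$ and $y\in B_x(r)$ lies in no exceptional ball with $s_b\ge t$, then $\eps_u(y,s)\le C\delta^{1/4}$ for all $s\in[t,r]$.
\end{lemma}

\begin{proof}
Consider the balls $B_y(s)$ with $y\in B_x(r)$, $s\le r$ and
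\begin{equation}\label{eq:bad}
s^2\fint_{B_y(s)}|\hess u|^2>\sqrt\delta\,(s/r)^{1/4}.
\end{equation}
Vitali's lemma gives a disjoint subfamily $B_{y_b}(s_b/5)$ such that each of these balls lies in some $B_{y_b}(s_b)$ with $s_b\ge s$. We have $\Vol(B_y(s))\ge c(s/r)^n\Vol(B_x(4r))$. Summing \eqref{eq:bad} over the subfamily therefore gives $\sqrt\delta\sum_b(s_b/r)^\alpha\le C\delta$.

For $y$ as in the statement, \eqref{eq:bad} fails for all $s\in[t,r]$. Since $|\nabla G|\le C|\hess u|$, the mean oscillation of $G$ on $B_y(s)$ is at most $C\delta^{1/4}(s/r)^{1/8}$. Now telescope over dyadic radii, starting from $\fint_{B_y(r)}|G-I|\le C\delta$.
\end{proof}

\section{Packing of Collapsed Balls via the Remainder Measure}\label{sec:pack}

We first show that the remainder measure detects lines. The identity used for part (b) below is the exact Bishop--Gromov formula of \cite[Lemma 2.2]{HLZ}.

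\begin{lemma}\label{lem:w}
Let $(Z,d,\m)$ be an $\mathrm{RCD}(0,l)$ space, $l\ge2$, that is not a point. Put
\[
\vartheta(z):=\lim_{s\to0}s^{-l}\m(B_z(s))\in(0,\infty],\qquad Z^*:=\{z:\lim_{s\to0}\spl_1(z,s)=0\}.
\]
\textup{(a)} $\mathcal H^{l-1}(\{\vartheta=\infty\}\setminus Z^*)=0$.

\noindent\textup{(b)} If $\m(B_o(s))=s^l$ for all $s>0$, then $Z^*\supset Z\setminus\{o\}$.
\end{lemma}

\begin{proof}
Fix $p\in Z$ and let $w:=l\m-\Delta(d_p^2/2)\ge0$. We claim that a point $z\ne p$ belongs to $Z^*$ if
\begin{equation}\label{eq:wsmall}
\lim_{s\to0}\frac{s\,w(B_z(s))}{\m(B_z(s))}=0 .
\end{equation}
Let $\eps\in(0,\frac12)$ and $s<d_p(z)/2$. Suppose that $d_p\le d_p(z)+(1-2\eps)s$ on $\{d_z=s\}$. Then
\[
\phi:=\bigl(d_p-d_p(z)-(1-\eps)d_z+\eps s\bigr)_+\,1_{B_z(s)}
\]
is Lipschitz, $\phi\le2\eps s$, and $\phi>0$ on $B_z(\eps s/2)$. Moreover $\langle\nabla\phi,\nabla d_p\rangle\ge\eps$ a.e. on $\{\phi>0\}$. Hence
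\[
\frac{\eps d_p(z)}2\Bigl(\frac\eps2\Bigr)^l\m(B_z(s))\le\int d_p\langle\nabla\phi,\nabla d_p\rangle\,d\m=\int\phi\,dw-l\int\phi\,d\m\le2\eps s\,w(B_z(s)).
\]
By \eqref{eq:wsmall} this is impossible for small $s$. So there are points $q_s$ with $d(z,q_s)=s$ and $d_p(q_s)\ge d_p(z)+s-o(s)$. Let $q_s'$ lie at distance $s$ from $z$ on a segment from $z$ to $p$. Then $d(q_s,q_s')\ge2s-o(s)$. Thus the base point of any tangent cone at $z$ is the midpoint of arbitrarily long segments. The cone contains a line, and the claim follows from (F4).

(a) Since $w$ is locally finite, Vitali's lemma gives $\limsup_{s\to0}s^{1-l}w(B_z(s))<\infty$ for $\mathcal H^{l-1}$-a.e. $z$. If also $\vartheta(z)=\infty$, then \eqref{eq:wsmall} holds.

(b) Take $p=o$. For every compactly supported Lipschitz $\psi$ on $[0,\infty)$,
\[
\int\psi(d_o)\,dw=\int\bigl(l\psi(d_o)+d_o\psi'(d_o)\bigr)d\m=l\int_0^\infty(s^l\psi)'\,ds=0 .
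\]
So $w=0$, and \eqref{eq:wsmall} holds everywhere.
\end{proof}

Next we treat balls that split off $n-1$ directions.

\begin{lemma}\label{lem:inj}
There is $\eps_0=\eps_0(n)\in(0,1)$ with the following property. Let $t\le\eps_0$, and let $u:B_x(t/\eps_0)\to\R^{n-1}$ be harmonic with $|\nabla u|\le C_0$ and $\eps_u(x,s)\le\eps_0$ for all $s\in[t,t/\eps_0]$. If $\Vol(B_x(t))\le\eps_0t^n$, then $|u(y)-u(x)|\ge t/2$ whenever $d(x,y)=t$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\eps_0\to0$ and rescale them so that $t=1$. By (F2) a subsequence converges to $\R^{n-1}\times Z$, and $u-u(x)$ converges to the projection. The limit of $y$ shows that $Z$ is not a point. Over an interior point of a segment in $Z$, each tangent cone of $\R^{n-1}\times Z$ splits off $\R^n$, and so equals $\R^n$ by (F4). By (F3), a ball of fixed small radius at bounded distance from $x$ has volume bounded below along the sequence. This contradicts $\Vol(B_x(1))\to0$.
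\end{proof}

Fix $v_n>0$ so small that $\Vol(B_x(r))\le v_nr^n$ implies $\Vol(B_x(t))\le\eps_0t^n$ for $r\le t\le1$. We call $B_x(r)$ \emph{collapsed} if $r\le1$ and $\Vol(B_x(r))\le v_nr^n$.

\begin{lemma}\label{lem:free}
For each $\tau\in(0,1)$ there is $\delta(\tau)>0$ with the following property. If $s\le\delta(\tau)$ and $\spl_{n-1}(x,s)<\delta(\tau)$, there are balls $B_{y_b}(s_b)$ with $\sum_bs_b^\alpha\le\tau s^\alpha$ such that
\[
\sum_{i\text{ free}}r_i^{n-1}\le Cs^{n-1}
\]
for any disjoint collapsed balls $B_{x_i}(r_i)$. Here $i$ is \emph{free} if $x_i\in B_x(s)$, $r_i\le s$, and $x_i$ lies in no $B_{y_b}(s_b)$ with $s_b\ge r_i$.
\end{lemma}

\begin{proof}
Take a splitting map $u$ into $\R^{n-1}$ from (F2), and its exceptional balls from Lemma~\ref{lem:prop}. For small $\delta(\tau)$ they satisfy the stated bound, and $\eps_u(x_i,t)\le\eps_0$ for free $i$ and $t\in[r_i,s]$.

Divide the free centers into $C$ groups of diameter at most $\eps_0s$. Two centers in one group have $d(x_i,x_k)\ge r_i+r_k$. Lemma~\ref{lem:inj} with $t=d(x_i,x_k)$ gives $|u(x_i)-u(x_k)|\ge(r_i+r_k)/2$. So within a group the balls $B_{u(x_i)}(r_i/2)\subset\R^{n-1}$ are disjoint. They all lie in a ball of radius $Cs$.
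\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
Call $(X,\nu)$ an \emph{obstruction} if $X$ is an $\mathrm{RCD}(0,n)$ space and $\nu\ne0$ is a finite Borel measure on $X$ such that:
\begin{enumerate}
\item[(i)] $\nu(B_x(s))\le s^{n-1}$ for all balls;
\item[(ii)] if $\tau\in(0,1)$ and $\spl_{n-1}(x,s)<\delta(\tau)$, then $\nu$-almost all of $B_x(s)$ is covered by countably many closed balls whose radii satisfy $\sum_bs_b^\alpha\le\tau s^\alpha$.
\end{enumerate}
We show that failure of the theorem yields an obstruction, and then that none exists.

\medskip
\noindent\textbf{Step 1. Passing (ii) to a limit.}
Let $(X_j,x_j,\nu_j)\to(X,x,\nu)$, the measures converging weakly. Suppose that $X_j$ contains closed balls $\bar B_{j,b}$ with radii $s_{j,1}\ge s_{j,2}\ge\cdots\ge0$ such that $\sum_bs_{j,b}^\alpha\le\tau s^\alpha$ and, for every $m$,
\begin{equation}\label{eq:tail}
\nu_j\Bigl(B_{x_j}(s)\setminus\bigcup_{b\le m}\bar B_{j,b}\Bigr)\le\sum_{b>m}s_{j,b}^{n-1}+o(1)\qquad(j\to\infty).
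\end{equation}
Then the conclusion of (ii) holds for $\nu$ on $B_x(s)$.

Indeed, we may assume that all the balls meet $B_{x_j}(s)$. Along a subsequence, the center and radius of $\bar B_{j,b}$ converge for each $b$ and define a closed ball $\bar B_b$, with $\sum_bs_b^\alpha\le\tau s^\alpha$. Since $s_{j,m}\le sm^{-1/\alpha}$ and $n-1=\alpha+\frac34$, the sum in \eqref{eq:tail} is at most $s^{n-1}m^{-3/(4\alpha)}$. By weak convergence, this also bounds the $\nu$-measure of the open set $B_x(s)\setminus\bigcup_{b\le m}\bar B_b$. Let $m\to\infty$.

\medskip
\noindent\textbf{Step 2. Construction of an obstruction.}
It suffices to consider finite families. For a finite disjoint family of collapsed balls put
\[
K(\varrho):=\sup_{x\in M,\ r\le\varrho}\ r^{1-n}\sum_{x_i\in B_x(r),\ r_i\le r}r_i^{n-1}<\infty .
\]
Suppose that for some integer $j$ we have $K(1/j)\le j$ for all manifolds and families. Then the theorem follows, because $B_p(1)$ is covered by $C(n,j)$ balls of radius $1/j$ and contains at most $C(n,j)$ centers with $r_i>1/j$.

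Otherwise there are manifolds $M_j$ and families with $K_j:=K(1/j)>j$. Choose a ball that attains half of the supremum, and rescale it to a unit ball $B_j$. Then $\Ric\ge-(n-1)j^{-2}$. In the new metric define
\[
\nu_j:=K_j^{-1}\sum_{x_i\in B_j,\ r_i\le1}r_i^{n-1}\delta_{x_i}.
\]
Its mass lies in $[\frac12,1]$. In any ball of radius $s$, the centers with $r_i\le s$ have $\nu_j$-mass at most $s^{n-1}$. The centers with $s<r_i\le1$ number at most $C$, so they have mass at most $C/K_j$. Hence a subsequential limit $(X,\nu)$ has $\nu\ne0$ and satisfies (i).

If $\spl_{n-1}(x,s)<\delta(\tau)$ in $X$, then Lemma~\ref{lem:free} applies to approximating balls in $M_j$ for large $j$. The free centers and those with $r_i>s$ have mass $o(1)$. Every other center in the approximating ball lies in some $B_{y_b}(s_b)$ with $r_i\le s_b$. This gives \eqref{eq:tail}, so (ii) holds.

\medskip
\noindent\textbf{Step 3. Blowing up an obstruction.}
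Let $(X,\nu)$ be an obstruction and let $E$ be a Borel set with $\nu(E)>0$. We claim that there are $y_j\in E$ and $t_j\to0$ such that $(X,t_j^{-1}d,y_j)$, with normalized reference measure, converges to the space of an obstruction.

Put $\theta_j:=\sup\{t^{1-n}\nu(E\cap B_y(t)):y\in E,\ t\le1/j\}\in(0,1]$, and choose $(y_j,t_j)$ attaining half of it. Let $\nu_j$ be the restriction of $\nu$ to $E\cap B_{y_j}(t_j)$, divided by $\theta_j(2t_j)^{n-1}$. Its mass lies in $[2^{-n},2^{1-n}]$. It satisfies (i) in the rescaled metric. For radii at least $\frac12$ this follows from the mass bound. For smaller radii, move the center into $E$ and double the radius.

Property (ii) survives restriction, scaling and multiplication by constants. Together with (i) it implies \eqref{eq:tail}. By (F4) and Step 1, a subsequential limit is an obstruction.

\medskip
\noindent\textbf{Step 4. Dimension reduction.}
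No obstruction splits off $\R^{n-1}$. Otherwise (i) and (ii) would give $\nu(B_x(s))\le\tau s^{n-1}$ for all $\tau$, and so $\nu=0$. Choose an obstruction $X=\R^k\times Z$ with $k$ as large as possible. Then $l:=n-k\ge2$, and $Z$ is $\mathrm{RCD}(0,l)$ by (F4). By (i),
\begin{equation}\label{eq:null}
\mathcal H^{l-1}(A)=0\quad\Longrightarrow\quad\nu(\R^k\times A)=0 .
\end{equation}
In particular $Z$ is not a point. Moreover,
\begin{equation}\label{eq:star}
\nu(\R^k\times Z^*)=0 .
\end{equation}
If not, Egorov's theorem gives a set $E$ of positive measure on whose projection to $Z$ we have $\spl_1(\cdot,s)\to0$ uniformly. Step 3 then yields an obstruction that splits off $\R^{k+1}$. Note that \eqref{eq:null} and \eqref{eq:star} hold for every obstruction of the form $\R^k\times Z$.

By \eqref{eq:null}, \eqref{eq:star} and Lemma~\ref{lem:w}(a), $\nu$-a.e. point projects into $\{\vartheta<\infty\}$. Choose $E$ of positive measure on whose projection $\m(B_z(s))/(\vartheta(z)s^l)\to1$ uniformly. Step 3 yields an obstruction $(\R^k\times Z',\nu')$ and a point $o\in Z'$ with $\m'(B_o(s))=s^l$ for all $s$. By Lemma~\ref{lem:w}(b), $Z'=(Z')^*\cup\{o\}$. Now \eqref{eq:null} and \eqref{eq:star} give $\nu'=0$, a contradiction.
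\end{proof}

\begin{corollary}\label{cor:cover}
There are $v=v(n)>0$ and a $\frac1{100}$-Lipschitz function $r:M\to(0,1]$ such that $\Vol(B_x(r(x)))\ge vr(x)^n$ for all $x$, and $B_x(s)$ is collapsed whenever $r(x)<1$ and $r(x)/10\le s\le1$. There is also a smooth partition of unity $\chi_i\ge0$, with $\chi_i$ supported in $B_{x_i}(r_i)$, $r_i=r(x_i)$, such that
\[
r_i|\nabla\chi_i|+r_i^2|\Delta\chi_i|\le C,\qquad\sum_{x_i\in B_p(1)}r_i^{n-1}\le C\quad\text{for all }p\in M .
\]
\end{corollary}

\begin{proof}
For small $v'>0$ put $r_0(y):=\sup\{s\le1:\mathcal V_y(s)\ge v'\}$ and
\[
r(x):=\inf_y\bigl(r_0(y)+d(x,y)/100\bigr).
\]
Then $0<r\le r_0$, which gives the lower volume bound. If $r(x)<1$, there is $y$ with $r_0(y)<\min\{1,2r(x)\}$ and $d(x,y)\le200r(x)$. For $r(x)/10\le s\le1$ we get $\Vol(B_x(s))\le\Vol(B_y(2001s))\le Cv's^n$. Choose $v'$ with $Cv'\le v_n$.

Take a maximal disjoint family of balls $B_{x_i}(r_i/10)$. The balls $B_{x_i}(r_i/2)$ cover $M$. The balls $B_{x_i}(r_i)$ have bounded overlap, and two that meet have comparable radii. Dividing the cutoff functions of (F1) by their sum gives $\chi_i$. The last bound follows from Theorem~\ref{thm:packing} for the terms with $r_i<1$, and from volume comparison for those with $r_i=1$.
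\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
(1) Fix $r\le1$ and a maximal $r$-separated subset of a unit ball in the limit. Far along the sequence, the balls of radius $r/3$ about approximating points are disjoint and collapsed. By Theorem~\ref{thm:packing} there are at most $Cr^{1-n}$ of them.

(2) Jiang and Naber proved $\fint_{B_x(1)}|\Ric|^q\le C(n,v,q)$ for $q<1$ when $\Vol(B_x(1))\ge v$; see \cite[Theorem 2.17]{Nab}. After rescaling, this gives $\int_{B_{x_i}(r_i)}|\Ric|^{1/2}\le Cr_i^{n-1}$ for the balls of Corollary~\ref{cor:cover}. Sum over $x_i\in B_p(2)$.
\end{proof}

\section{Spectral Cluster Estimate via Conical Functions}\label{sec:conical}

In this section and the next, $M$ is closed, $\Vol(B_p(1))\ge v$, and constants depend on $n$ and $v$. Let $\ph_j$ be a real orthonormal eigenbasis, with $-\Delta\ph_j=E_j\ph_j$ and $E_j=\lambda_j^2$. Given a parameter $W\ge1$, we write $A\lesssim B$ for $A\le C(1+\log W)^CB$.

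\begin{proposition}\label{prop:U}
For every $W\ge1$ there is a smooth map $U=(u_1,\dots,u_L):M\to\R^L$, supported in $B_p(4)$, with $L\le C(1+\log W)$,
\[
|u_a|+|\nabla u_a|\le C,\qquad\int|\hess u_a|^2\le CW^{1/4},\qquad\Vol(B_p(2)\setminus\Omega_W)\le CW^{-7/4}.
\]
Here $\Omega_W:=\{\gamma\ge g\}$ and $\gamma:=\sum_adu_a\otimes du_a$.
\end{proposition}

\begin{proof}
Let $\delta=\delta(n)$ be small. By (F2) and (F3) there is a small $\sigma>0$ such that $B_x(r)$ has a $\delta$-splitting map into $\R^n$ if $r\le\sigma^2$ and $\mathcal V_x(r/\sigma)\ge1-\sigma$.

For each dyadic $r\le1$ fix a maximal $r$-separated subset of $M$, and call the balls of radius $r$ about its points \emph{net balls}. A net ball $B_x(r)$ is \emph{regular} if $r\le\sigma^2$ and $\mathcal V_y(r/\sigma)\ge1-\sigma$ for all $y\in B_x(2r)$. A net ball of radius at most $r/4$ that meets a regular ball of radius $r$ is regular. By (F5), at most $Cr^{2-n}$ non-regular net balls of radius $r$ meet $B_p(2)$.

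Let $\mathcal F_0$ consist of the regular balls that share a point of $B_p(2)$ with a non-regular net ball of twice their radius. Since $M$ is smooth and compact, all sufficiently small net balls are regular. So $\mathcal F_0$ covers $B_p(2)$, and
\[
\sum_{B\in\mathcal F_0}r_B^\alpha\le C\sum_{r\text{ dyadic}}r^{1/4}\le C .
\]

Fix a splitting map $u_B$ for each regular ball $B$. For each of its exceptional balls $B_{y_b}(s_b)$, take the net balls with radius in $(s_b/2,s_b]$ that meet $B\cap B_{y_b}(s_b)$, and call them the children of $B$. For small $\delta$ their radii satisfy $\sum r^\alpha\le\frac12(r_B/4)^\alpha$, so they are regular. The family $\mathcal F$ formed by $\mathcal F_0$ and all descendants therefore has $\sum_{\mathcal F}r_B^\alpha\le C$.

For $B=B_x(r)\in\mathcal F$ put $w_B:=2\phi_B(u_B-u_B(x))$, with $\phi_B$ from (F1). It is supported in $B_p(4)$, and $r^{-1}|w_B|+|\nabla w_B|+r|\Delta w_B|\le C$. Hence $\int|\hess w_B|^2\le Cr^{n-2}$. For each dyadic $r\ge1/W$, divide the balls of radius $r$ in $\mathcal F$ into $C$ classes with disjoint doubles, and add the maps $w_B$ within each class. Let $U$ list the components of these sums. The Hessian bound follows from $\sum_{r_B\ge1/W}r_B^{n-2}\le W^{1/4}\sum r_B^\alpha$.

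Let $y\in B_p(2)$ lie in no ball of $\mathcal F$ of radius less than $1/W$. Passing to children as long as possible, we reach a ball $B\ni y$ with $r_B\ge1/W$ such that $y$ lies in none of its exceptional balls. Letting $t\to0$ in Lemma~\ref{lem:prop} gives $G(y)\ge\frac12I$ for $u_B$, so $y\in\Omega_W$. Thus $\Vol(B_p(2)\setminus\Omega_W)\le C\sum_{r_B<1/W}r_B^n\le CW^{-7/4}$.
\end{proof}

Fix a smooth $\theta:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Regard $\gamma$ as an endomorphism and put
\[
\zeta:=\det\theta(2\gamma),\qquad\eta:=\det\theta(4\gamma),\qquad h:=1_{B_p(4)}+\sum_a|\hess u_a| .
\]
The functions $\zeta$ and $\eta$ are smooth. We have $\zeta=1$ on $\Omega_W$, $\eta=1$ on $\operatorname{supp}\zeta$, and $\gamma\ge g/4$ on $\operatorname{supp}\eta$. Also
\[
|\nabla\gamma|+|\nabla\zeta|+|\nabla\eta|\le Ch,\qquad\|h\|_2\lesssim W^{1/8}.
\]
The conical function $F_x:=\frac12|U-U(x)|^2$ satisfies
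\begin{equation}\label{eq:conical}
|\hess F_x-\gamma|\le h\,|U-U(x)| .
\end{equation}

\begin{lemma}\label{lem:mor}
Let $\mu\ge1$ and $f\in C^\infty(M)$. Put $q:=(\Delta+\mu^2)f$ and $\en:=f^2+\mu^{-2}|\nabla f|^2$. Then for $x\in B_p(4)$,
\[
P_{\mu^{-2}}(\eta^2f^2)(x)\lesssim\mu^{n-1}\mathcal E,\qquad\mathcal E:=\int\eta h\,\en+\mu^{-1}\int\eta^2|q|\sqrt{\en}.
\]
\end{lemma}

\begin{proof}
For a vector field $X$ and a Lipschitz function $m$, integration by parts gives
\begin{align}
\int\langle\nabla_{\nabla f}X,\nabla f\rangle&=\frac12\int(|\nabla f|^2-\mu^2f^2)\dv X-\int q\,Xf,\label{eq:m1}\\
\int m(|\nabla f|^2-\mu^2f^2)&=-\int f\langle\nabla m,\nabla f\rangle-\int mfq.\label{eq:m2}
\end{align}
Let $z:=|U-U(x)|$, $R\ge1/\mu$ and $b:=(R^2+2F_x)^{1/2}$. Put $T:=b^{-1}(\gamma-db\otimes db)$. By \eqref{eq:conical} and the inequality $db\otimes db\le z^2b^{-2}\gamma$,
\[
|\hess b-T|\le h,\qquad T\ge R^2b^{-3}\gamma,\qquad|\nabla b|+b|T|\lesssim1,\qquad|\nabla\tr T|\lesssim b^{-2}+b^{-1}h .
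\]
Take $X=\eta^2\nabla b$ in \eqref{eq:m1}, so that $|\nabla X-\eta^2T|\lesssim\eta h$. Estimate the part $\eta^2\tr T$ of $\dv X$ by \eqref{eq:m2} with $m=\eta^2\tr T$. Using $b^{-1}\le\mu$ and $|f||\nabla f|\le\mu\en$, we obtain
\[
\frac1R\int_{\{z\le2R\}}\eta^2\mu^{-2}|\nabla f|^2\lesssim\mathcal E+\mu^{-1}\int\eta^2b^{-2}\en .
\]
By \eqref{eq:m2} with $m=\eta^2\min\{1,(2-z/R)_+\}$, the same bound holds for $R^{-1}\int_{\{z\le R\}}\eta^2f^2$.

For $\Lambda\ge1$ let $\Sigma:=\sup_{R\ge\Lambda/\mu}R^{-1}\int_{\{z\le R\}}\eta^2\en$, which is finite. A dyadic decomposition in $z$ gives $\int\eta^2b^{-2}\en\le C\Sigma/R$ for $R\ge\Lambda/\mu$. Thus $\Sigma\lesssim\mathcal E+\Sigma/\Lambda$. A suitable $\Lambda\lesssim1$ absorbs the last term, and then $\Sigma\lesssim\mathcal E$.

Since $z\lesssim d_x$, it follows that $\int_{B_x(k/\mu)}\eta^2f^2\lesssim k\mathcal E/\mu$ for all $k\ge1$. Sum against the Gaussian bound (F6).
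\end{proof}

For $\mu\ge1$ and $0<W'\le8\mu$ define
\[
J(W'):=\{j:|\lambda_j-\mu|\le W'\},\qquad\rho_{W'}:=\sum_{j\in J(W')}\bigl(\ph_j^2+\mu^{-2}|\nabla\ph_j|^2\bigr).
\]
Parseval's identity for $\mathsf p_t(x,\cdot)$ and $\nabla_x\mathsf p_t(x,\cdot)$ at $t=\mu^{-2}$, together with (F6), gives
\begin{equation}\label{eq:trivial}
\rho_{W'}\le C\mu^n\qquad\text{on }B_p(5).
\end{equation}

\begin{proposition}\label{prop:cluster}
If $W\le W'\le8\mu$, there is a function $\kappa\ge0$ on $B_p(4)$ with
\begin{equation}\label{eq:cluster}
\rho_{W'}\lesssim\mu^{n-1}(W'+\kappa)\quad\text{on }\{\eta=1\},\qquad\|\kappa\|_2\lesssim W^{1/16}W'^{1/2}.
\end{equation}
If $W\le\mu/2$, then
\begin{equation}\label{eq:badset}
\int_{B_p(2)\setminus\Omega_W}\rho_W\lesssim\mu^{n-1}W^{-5/16}.
\end{equation}
\end{proposition}

\begin{proof}
Write $J=J(W')$ and $\rho=\rho_{W'}$. Given $x$ and an orthonormal basis $\partial_i$ of $T_xM$, put $f_0:=\sum_J\ph_j(x)\ph_j$ and $f_i:=\mu^{-1}\sum_J\partial_i\ph_j(x)\ph_j$. Define
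\[
\Pi(x,y):=\sum_{i=0}^n\Bigl(f_i^2+\mu^{-2}|\nabla f_i|^2+(\mu W')^{-2}|(\Delta+\mu^2)f_i|^2\Bigr)(y).
\]
For $j\in J$ we have $|E_j-\mu^2|\le C\mu W'$. Orthogonality and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Pi}
\int\Pi(x,y)\,dy\le C\rho(x),\qquad\int\Pi(x,y)\,dx\le C\rho(y),\qquad\Pi(x,y)\le C\rho(x)\rho(y).
\end{equation}

Let $x\in B_p(4)$. For $t=c\mu^{-2}$ with $c$ small, (F6) gives $\mathsf p_t+\mu^{-1}|\nabla_x\mathsf p_t|\le C\mathsf p_{\mu^{-2}}$. Hence
\[
\rho(x)\le C\Bigl(P_tf_0+\mu^{-1}\sum_{i\ge1}\partial_iP_tf_i\Bigr)(x)\le C\Bigl(\sum_{i\ge0}P_{\mu^{-2}}(f_i^2)(x)\Bigr)^{1/2}.
\]
Square this, use $\eta(x)^2\le2\eta(y)^2+2|\eta(x)-\eta(y)|^2$, and apply Lemma~\ref{lem:mor}. The result is
\begin{equation}\label{eq:point}
\eta(x)^2\rho(x)^2\lesssim\mu^{n-1}\int(\eta h+W'\eta^2)(y)\Pi(x,y)\,dy+\mu^{2n-2}\beta(x),
\end{equation}
where $\beta(x):=1+\mu^2\int\mathsf p_{\mu^{-2}}(x,y)|\eta(x)-\eta(y)|^2dy$. For the last term we used \eqref{eq:trivial} and \eqref{eq:Pi} as follows. Where $d(x,y)\le1$ we have $\Pi\le C\mu^{2n}$. Elsewhere $\mathsf p_{\mu^{-2}}\le C\mu^{n-2}$, while $\int\Pi\,dy\le C\mu^n$.

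The inequality $\langle\eta,\eta-P_t\eta\rangle\le t\|\nabla\eta\|_2^2$ gives $\int_{B_p(4)}\beta\lesssim W^{1/4}$. Put $A:=\mu^{1-n}\|\eta\rho\|_2$. Integrating \eqref{eq:point} in $x$ gives $A^2\lesssim\|h+W'\eta\|_2A+W^{1/4}$, so $A\lesssim W'$. Now define
\[
\kappa(x)^2:=\mu^{1-n}\int(\eta h)(y)\Pi(x,y)\,dy+\beta(x).
\]
Then $\int\kappa^2\lesssim\|h\|_2A+W^{1/4}\lesssim W^{1/8}W'$. Where $\eta=1$, \eqref{eq:point} gives $\rho^2\lesssim\mu^{n-1}W'\rho+\mu^{2n-2}\kappa^2$. This proves \eqref{eq:cluster}.

For \eqref{eq:badset}, let $W_m:=2^mW$ and $D_m:=B_p(2)\setminus\Omega_{W_m}$. Let $m_*$ be the first index with $W_{m_*}\ge\mu$. Then $D_0\subset D_{m_*}\cup\bigcup_{m<m_*}(D_m\cap\Omega_{W_{m+1}})$. Apply \eqref{eq:cluster} with both parameters equal to $W_{m+1}$. Since $\Vol(D_m)\le CW_m^{-7/4}$,
\[
\int_{D_m\cap\Omega_{W_{m+1}}}\rho_W\le C(1+\log W_m)^C\mu^{n-1}\bigl(W_m^{1-7/4}+W_m^{9/16-7/8}\bigr).
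\]
By \eqref{eq:trivial}, the integral over $D_{m_*}$ is at most $C\mu^{n-7/4}$. Sum over $m$.
\end{proof}

\section{Quantitative Spectral Cone via Sum Rules}\label{sec:cone}

We keep the assumptions of Section~\ref{sec:conical}. Let $\chi\ge0$ be smooth and supported in $B_p(1)$, with $\chi+|\nabla\chi|+|\Delta\chi|\le1$. Put $m_j:=\int\chi\ph_j^2$. Our goal is the following local law.

\begin{theorem}\label{thm:local}
For all $\lambda\ge1$,
\[
\Bigl|\sum_{\lambda_j\le\lambda}m_j-c_n\lambda^n\int\chi\Bigr|\le C(n,v)\lambda^{n-1}.
\]
\end{theorem}

For a function $u$ write $u_{jk}:=\int u\ph_j\ph_k$. For a smooth vector field $X$ put $\mathcal D^X:=2X+\dv X$ and
\[
D^X_{jk}:=\langle\mathcal D^X\ph_j,\ph_k\rangle=\int(\ph_kX\ph_j-\ph_jX\ph_k)=-D^X_{kj}.
\]
Integration by parts gives
\begin{equation}\label{eq:D1}
D^{\nabla u}_{jk}=(E_j-E_k)u_{jk},\qquad\sum_kD^X_{jk}u_{jk}=\langle\mathcal D^X\ph_j,u\ph_j\rangle=-\int(Xu)\ph_j^2 .
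\end{equation}
The tensor
\[
S_{jk}:=d\ph_j\otimes d\ph_k+d\ph_k\otimes d\ph_j-\Bigl(\langle\nabla\ph_j,\nabla\ph_k\rangle-\frac{E_j+E_k}2\ph_j\ph_k\Bigr)g
\]
has divergence $\frac12(E_j-E_k)(\ph_kd\ph_j-\ph_jd\ph_k)$. Therefore
\begin{equation}\label{eq:D2}
(E_j-E_k)D^X_{jk}=-2\int\langle S_{jk},\nabla X\rangle .
\end{equation}
Fix $1\le W\le\mu/2$, and put $\omega_{jk}:=\min\{1,|E_j-E_k|/(\mu W)\}$.

\begin{lemma}\label{lem:Q}
If $X$ is supported in $B_p(2)$, $|X|\lesssim1$ and $\int|\nabla X|^2\lesssim W^{1/4}$, then
\[
Q(X):=\sum_{j\in J(W)}\sum_k\omega_{jk}^2|D^X_{jk}|^2\lesssim\mu^{n+1}W^{-5/16}.
\]
\end{lemma}

\begin{proof}
The function $Q^{1/2}$ is a seminorm, and both $\zeta X$ and $X':=(1-\zeta)X$ satisfy the hypotheses. Note that $\mu^nW^{1/4}\le\mu^{n+1}W^{-3/4}$. By \eqref{eq:trivial} and \eqref{eq:badset},
\[
Q(X')\le\sum_{j\in J(W)}\|\mathcal D^{X'}\ph_j\|_2^2\lesssim\mu^2\int_{B_p(2)\setminus\Omega_W}\rho_W+\mu^nW^{1/4}\lesssim\mu^{n+1}W^{-5/16}.
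\]
So we may assume that $X$ is supported in $\{\eta=1\}$.

Let $W\le W'\le8\mu$. For a tensor field $A$, let $Y^A$ be the matrix with entries $-2\int\langle S_{jk},A\rangle$, $j,k\in J(W')$. Its Hilbert--Schmidt norm and trace norm satisfy
\[
\|Y^A\|_{\mathrm{HS}}^2\le C\mu^4\int|A|^2\rho_{W'},\qquad\|Y^A\|_{\tr}\le C\mu^2\int|A|\rho_{W'} .
\]
The first bound is Bessel's inequality for the orthonormal systems $\ph_k$ and $\nabla\ph_k/\lambda_k$. The second holds because, at each point, $(\langle S_{jk},A\rangle)_{jk}$ is a sum of $C$ rank one matrices of norm at most $C\mu^2|A|\rho_{W'}$.

By \eqref{eq:D2}, $Y:=Y^{\nabla X}$ is the commutator of $\operatorname{diag}(E_j-\mu^2)$ with $(D^X_{jk})_{j,k\in J(W')}$. These matrices have operator norms $\le C\mu W'$ and $\lesssim\mu$, respectively. So $\|Y\|_{\mathrm{op}}\lesssim\mu^2W'$.

Write $\nabla X=A+B$, where $A$ is the restriction of $\nabla X$ to $\{|\nabla X|\le W'\}$. Then $\|Y\|_{\mathrm{HS}}^2\le\|Y\|_{\mathrm{HS}}\|Y^A\|_{\mathrm{HS}}+\|Y\|_{\mathrm{op}}\|Y^B\|_{\tr}$. With \eqref{eq:cluster} this yields
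\[
\|Y\|_{\mathrm{HS}}^2\lesssim\mu^4\int\min\{|\nabla X|^2,W'|\nabla X|\}\rho_{W'}\lesssim\mu^{n+3}W'\bigl(\|\nabla X\|_2^2+\|\nabla X\|_2\|\kappa\|_2\bigr).
\]
Consequently
\begin{equation}\label{eq:block}
\sum_{j,k\in J(W')}\frac{|E_j-E_k|^2}{(\mu W')^2}|D^X_{jk}|^2\lesssim\mu^{n+1}\bigl(W^{1/4}W'^{-1}+W^{3/16}W'^{-1/2}\bigr).
\end{equation}
The case $W'=2W$ bounds the terms of $Q(X)$ with $k\in J(2W)$. If $W'\ge4W$, $j\in J(W)$ and $k\in J(W')\setminus J(W'/2)$, then $|E_j-E_k|\ge\mu W'/8$. So the sum of \eqref{eq:block} over $W'=2^mW\le8\mu$ bounds all terms with $\lambda_k\le5\mu$ as required.

If $\lambda_k>5\mu$, then $E_k-E_j\ge E_k/2$. By \eqref{eq:D2} and Bessel's inequality, these terms contribute at most $C\int|\nabla X|^2\rho_W\lesssim\mu^nW^{1/4}$.
\end{proof}

A \emph{$(\mu,W)$-bump} is a smooth function $\psi$ supported in $[\mu-W,\mu+W]$ with $|\psi^{(i)}|\le W^{-i}$ for $i=0,1,2$.

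\begin{proposition}\label{prop:cone}
If $1\le W\le\mu/2$ and $\psi$ is a $(\mu,W)$-bump with $\int\psi(s)s^{n-1}ds=0$, then $|\sum_jm_j\psi(\lambda_j)|\le C\mu^{n-1}W^{-1/4}$.
\end{proposition}

\begin{proof}
Define $\Phi(s^2):=s^{-n}\int_0^s\psi(t)t^{n-1}dt$. It vanishes for $|s-\mu|\ge W$, and
\[
n\Phi(E)+2E\Phi'(E)=\psi(\sqrt E),\qquad|\Phi^{(i)}|\le C\mu^{-2}(\mu W)^{1-i}\quad(0\le i\le3).
\]
Write $\Phi_j=\Phi(E_j)$ and $\Phi_j'=\Phi'(E_j)$. Put
\[
K_{jk}:=\frac{\Phi_j'+\Phi_k'}2-\frac{\Phi_j-\Phi_k}{E_j-E_k},
\]
with $K_{jk}=0$ if $E_j=E_k$. The error bound for the trapezoidal rule and the mean value theorem give
\begin{equation}\label{eq:K}
|K_{jk}|\le C\mu^{-2}\omega_{jk}^2,\qquad|\Phi_j'-\Phi_k'|\le C\mu^{-2}\omega_{jk}.
\end{equation}
Both quantities vanish unless $j$ or $k$ lies in $J(W)$.

Let $V$ be a smooth vector field and $u$ a smooth function. By \eqref{eq:D1} and antisymmetry, $\sum_j\Phi_j\int(Vu)\ph_j^2=-\frac12\sum_{j,k}(\Phi_j-\Phi_k)D^V_{jk}u_{jk}$. Combining this with Parseval's identity gives the sum rule
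\begin{equation}\label{eq:sumrule}
\sum_j\Phi_j\int(Vu)\ph_j^2+\frac12\sum_j\Phi_j'\langle\mathcal D^V\ph_j,\mathcal D^{\nabla u}\ph_j\rangle=\frac12\sum_{j,k}K_{jk}D^V_{jk}D^{\nabla u}_{jk}.
\end{equation}
The sums converge absolutely, because one index ranges over a finite set.

Let $\phi$ be the cutoff function of (F1) for $B_p(1)$. Apply \eqref{eq:sumrule} with $u=\phi u_a$ and $V=V_a:=\chi\zeta\gamma^{-1}\nabla u_a$, and sum over $a$. Both $V_a$ and $X_a:=\nabla(\phi u_a)$ satisfy the hypotheses of Lemma~\ref{lem:Q}. Moreover
\begin{equation}\label{eq:dual}
\sum_a\langle V_a,X_a\rangle=n\chi\zeta,\qquad\sum_a(V_a\ph_j)(X_a\ph_j)=\chi\zeta|\nabla\ph_j|^2 .
\end{equation}
Call a term \emph{negligible} if its absolute value is $\lesssim\mu^{n-1}W^{-5/16}$. By \eqref{eq:K}, the right side of \eqref{eq:sumrule} is at most $C\mu^{-2}Q(V_a)^{1/2}Q(X_a)^{1/2}$ in absolute value, so it is negligible.

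On the left side, dropping the index $a$, we expand
\begin{align*}
\langle\mathcal D^V\ph_j,\mathcal D^X\ph_j\rangle={}&4\int(V\ph_j)(X\ph_j)-\int(\dv V)(\dv X)\ph_j^2\\
&+\langle(\dv V)\ph_j,\mathcal D^X\ph_j\rangle+\langle(\dv X)\ph_j,\mathcal D^V\ph_j\rangle .
\end{align*}
By \eqref{eq:trivial}, the second term contributes $\lesssim\mu^{n-2}W^{1/4}$, which is negligible. For the third term put $f=\dv V$. Antisymmetry and \eqref{eq:K} give
\[
\Bigl|\sum_j\Phi_j'\langle f\ph_j,\mathcal D^X\ph_j\rangle\Bigr|=\frac12\Bigl|\sum_{j,k}(\Phi_j'-\Phi_k')f_{jk}D^X_{jk}\Bigr|\le C\mu^{-2}Q(X)^{1/2}\Bigl(\int f^2\rho_W\Bigr)^{1/2}.
\]
This is negligible, since $\int f^2\rho_W\lesssim\mu^{n+1}W^{-3/4}$. The fourth term is handled in the same way. By \eqref{eq:dual}, it follows that
\[
\sum_j\Bigl(n\Phi_j\int\chi\zeta\ph_j^2+2\Phi_j'\int\chi\zeta|\nabla\ph_j|^2\Bigr)
\]
is negligible. By \eqref{eq:badset} we may replace $\zeta$ by $1$ here.

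Finally, $\int\chi|\nabla\ph_j|^2=E_jm_j+\frac12\int(\Delta\chi)\ph_j^2$, and the last integral contributes at most $C\mu^{n-2}$. So $\sum_jm_j\psi(\lambda_j)$ is negligible. The spare factor $W^{-1/16}$ absorbs the logarithms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $\mathcal R(\psi):=\sum_jm_j\psi(\lambda_j)-nc_n\int\chi\cdot\int\psi(s)s^{n-1}ds$.

\medskip
\noindent\textbf{Step 1. Adding the scales.}
Fix a non-zero $\psi_0\ge0$ in $C_c^\infty(-1,1)$. For $1\le W\le\mu/4$, let $\psi_{\mu,W}$ be the multiple of $\psi_0((s-\mu)/W)$ with $\int\psi_{\mu,W}s^{n-1}ds=1$. Then $c\mu^{n-1}W\psi_{\mu,W}$ is a $(\mu,W)$-bump. Put $\Theta(\mu,W):=\mathcal R(\psi_{\mu,W})$. Proposition~\ref{prop:cone}, applied to differences, gives
\begin{align*}
|\Theta(\mu,W)-\Theta(\mu,W')|&\le CW^{-5/4}&&\text{for }W\le W'\le\min\{2W,\mu/4\},\\
|\Theta(\mu,\mu/4)-\Theta(\mu',\mu'/4)|&\le C\mu^{-5/4}&&\text{for }\mu'=9\mu/8 .
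\end{align*}
On the fixed smooth manifold $M$, the classical local Weyl law \cite{Hor} gives $\Theta(\mu,\mu/4)\to0$ as $\mu\to\infty$. Summing two geometric series, we get $|\Theta(\mu,W)|\le CW^{-5/4}$.

Given any $(\mu,W)$-bump $\psi$, subtract $(\int\psi s^{n-1}ds)\psi_{\mu,W}$ and apply Proposition~\ref{prop:cone} once more. This gives
\begin{equation}\label{eq:bump}
|\mathcal R(\psi)|\le C\mu^{n-1}W^{-1/4},\qquad1\le W\le\mu/4 .
\end{equation}

\noindent\textbf{Step 2. The sharp cutoff.}
For $\lambda\ge8$, let $0\le\Psi_\lambda\le1$ be smooth, equal to $1$ on $[5,\lambda]$ and supported in $[4,\lambda+1]$, with its first two derivatives bounded by $C$. A Whitney partition of unity writes $\Psi_\lambda$ as a sum of bounded multiples of $(\mu,W)$-bumps, where $\mu\in[4,\lambda+1]$ and $W=\frac14\min\{\mu,\lambda+5-\mu\}$. At most $C$ of them have $W$ in any one dyadic range. By \eqref{eq:bump},
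\[
|\mathcal R(\Psi_\lambda)|\le C\lambda^{n-1}\sum_{i\ge0}2^{-i/4}\le C\lambda^{n-1}.
\]
We have $m_j\ge0$, and $\sum_{\lambda_j\le9}m_j\le C$ by \eqref{eq:trivial}. This settles the case $\lambda\le9$. For $\lambda\ge9$, use $\Psi_{\lambda-1}\le1_{[0,\lambda]}\le\Psi_\lambda+1_{[0,9]}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Constants again depend only on $n$. For $\lambda\ge1$, (F6) gives $\sum_{\lambda_j\le\lambda}\ph_j(x)^2\le C/\Vol(B_x(1/\lambda))$ at every $x\in M$. Hence
\begin{equation}\label{eq:oneball}
\int_{B_y(2/\lambda)}\Bigl(\sum_{\lambda_j\le\lambda}\ph_j^2+c_n\lambda^n\Bigr)\le C\qquad\text{for all }y\in M .
\end{equation}
In particular $N(2)+\Vol(M)\le C\Cov(M)$, which proves \eqref{eq:main} for $\lambda\le2$.

Let $\lambda\ge2$, and take $r(\cdot)$, $x_i$, $r_i$, $\chi_i$ from Corollary~\ref{cor:cover}. Then
\[
N(\lambda)-c_n\Vol(M)\lambda^n=\sum_iR_i,\qquad R_i:=\int\chi_i\Bigl(\sum_{\lambda_j\le\lambda}\ph_j^2-c_n\lambda^n\Bigr).
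\]
If $\lambda r_i\ge1$, apply Theorem~\ref{thm:local} to the metric $r_i^{-2}g$, the function $\chi_i/C$ and the frequency $\lambda r_i$, with $v=v(n)$. This gives $|R_i|\le C(\lambda r_i)^{n-1}$. By Corollary~\ref{cor:cover},
\[
\sum_{\lambda r_i\ge1}|R_i|\le C\lambda^{n-1}\sum_ir_i^{n-1}\le C\Cov(M)\lambda^{n-1}.
\]

The remaining $\chi_i$ are supported in $E:=\{x:r(x)<2/\lambda\}$. Take a maximal disjoint family of balls of radius $1/\lambda$ centered in $E$. They are collapsed by Corollary~\ref{cor:cover}, so by Theorem~\ref{thm:packing} there are at most $C\Cov(M)\lambda^{n-1}$ of them. Their doubles cover $E$, and \eqref{eq:oneball} gives
\[
\sum_{\lambda r_i<1}|R_i|\le C\Cov(M)\lambda^{n-1}.
\]
This proves \eqref{eq:main}.

If $\Ric\ge0$, apply \eqref{eq:main} to $D^{-2}g$, for which $\Cov\le C$. This gives the bound $C(1+D\lambda)^{n-1}$. For $k\ge1$ put $\bar\lambda_k:=(k/(c_n\Vol(M)))^{1/n}$. We have $N(\lambda_k-0)\le k<N(\lambda_k)$, and $D\lambda_k\ge\pi/2$ by \cite{LY80}. Therefore
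\[
\lambda_k^{n-1}|\lambda_k-\bar\lambda_k|\le|\lambda_k^n-\bar\lambda_k^n|\le\frac{C(D\lambda_k)^{n-1}}{\Vol(M)},
\]
which is \eqref{eq:eigen}. \qed

\begin{thebibliography}{CKSTT}
\bibitem[ABS]{ABS} G. Antonelli, E. Bru\`e, D. Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).
\bibitem[AHT]{AHT} L. Ambrosio, S. Honda, D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $RCD^*(K,N)$-spaces}, arXiv:1701.03906.
\bibitem[Ava]{Ava} V. G. Avakumovi\'c, \emph{\"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten}, Math. Z. 65 (1956).
\bibitem[BI]{BI} M. Bronstein, V. Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients I}, Comm. Partial Differential Equations 28 (2003).
\bibitem[BMS]{BMS} E. Bru\`e, A. Mondino, D. Semola, \emph{The metric measure boundary of spaces with Ricci curvature bounded below}, arXiv:2205.10609.
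\bibitem[BNS]{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).
\bibitem[Bus]{Bus} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[CC96]{CC96} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CC97]{CC97} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I}, J. Differential Geom. 46 (1997).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).
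\bibitem[Col]{Col} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
\bibitem[CPR]{CPR} Y. Chitour, D. Prandi, L. Rizzi, \emph{Weyl's law for singular Riemannian manifolds}, arXiv:1903.05639.
\bibitem[DHPW]{DHPW} X. Dai, S. Honda, J. Pan, G. Wei, \emph{Singular Weyl's law with Ricci curvature bounded below}, arXiv:2208.13962.
\bibitem[Fed]{Fed} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970).
\bibitem[Gig13]{Gig13} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.
\bibitem[Gig15]{Gig15} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem[GMS]{GMS} N. Gigli, A. Mondino, G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).
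\bibitem[Gro]{Gro} M. Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.
\bibitem[HKP]{HKP} A. Hassannezhad, G. Kokarev, I. Polterovich, \emph{Eigenvalue inequalities on Riemannian manifolds with a lower Ricci curvature bound}, J. Spectr. Theory 6 (2016).
\bibitem[HLZ]{HLZ} Z. Huang, B. Luo, J. Zhou, \emph{Quantitative rigidity of Ricci nonnegative manifolds via the regular Green constant}, arXiv preprint, October 2026.
\bibitem[H\"or]{Hor} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).
\bibitem[HS]{HS} E. M. Harrell, J. Stubbe, \emph{Trace identities for commutators, with applications to the distribution of eigenvalues}, arXiv:0903.0563.
\bibitem[HZ]{HZ} T. Hao, J. Zhu, \emph{A counterexample to Yau's conjectured asymptotic scalar-curvature integral bound}, arXiv:2609.06533.
\bibitem[JLZ]{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
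\bibitem[Lev]{Lev} B. M. Levitan, \emph{On the asymptotic behavior of the spectral function of a self-adjoint differential equation of the second order}, Izv. Akad. Nauk SSSR Ser. Mat. 16 (1952).
\bibitem[LY80]{LY80} P. Li, S.-T. Yau, \emph{Estimates of eigenvalues of a compact Riemannian manifold}, Proc. Sympos. Pure Math. 36 (1980).
\bibitem[LY86]{LY86} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).
\bibitem[Nab]{Nab} A. Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020), 104.
\bibitem[PV]{PV} B. Perthame, L. Vega, \emph{Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. 164 (1999).
\bibitem[See]{See} R. Seeley, \emph{A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. 29 (1978).
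\bibitem[Xu]{Xu} G. Xu, \emph{Integral of scalar curvature under volume collapse}, arXiv:2609.10160.
\bibitem[ZZ]{ZZ} H.-C. Zhang, X.-P. Zhu, \emph{Weyl's law on $RCD^*(K,N)$ metric measure spaces}, arXiv:1701.01967.
\end{thebibliography}
\end{document}
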